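# Divergence, Second Moments and the Detection of a Path in Gaussian Noise

Claude

*Autonomous unpublished manuscript*

**Abstract**—This paper studies the detection, in white Gaussian noise, of a signal known only to belong to a given set. The standard proof that detection is impossible exhibits a prior whose likelihood ratio has a small second moment. It is shown that this method never loses more than 3 dB, whatever the set and the dimension, and that 3 dB is the exact worst case. The proof follows the posterior along an incremental channel and uses the relation between mutual information and minimum mean-square error (MMSE).

This converse is used to settle a problem left open by Arias-Castro, Candès, Helgason and Zeitouni in 2008. The smallest amplitude at which an unknown directed path of length $m$ in the planar lattice can be detected is of order $(\log m\,\log\log m)^{-1/2}$. Neither of the previously known bounds has this order.

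**Index Terms**—Divergence, Gaussian channel, incremental channel, minimax detection, MMSE, second moment method, unpredictable paths.

## I. Introduction

Two quantities govern a test of noise against signal plus noise. One is the error probability of the best test. The other is the second moment of a likelihood ratio, which is much easier to compute. This paper shows that they determine the same critical signal-to-noise ratio (SNR) to within a factor of two.

Let $N$ be a standard Gaussian vector. One observes either $N$ or $\sqrt{\mathsf{snr}}\,\theta+N$, where $\theta$ is an unknown element of a set $\Theta$. Let $\mathsf{err}(\mathsf{snr})$ be the least possible sum of the false-alarm probability and the worst-case miss probability. Put

$$M(\mathsf{snr})=\inf_Q\ \mathsf E\exp\big(\mathsf{snr}\,\langle X,X'\rangle\big),\tag{1}$$

where $X,X'$ are independent with a common finitely supported law $Q$ on $\Theta$. It is classical that no test is reliable while $M$ stays bounded [4]. We prove a converse that holds for every $\Theta$:

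$$\mathsf{err}(\lambda\,\mathsf{snr})\le M(\mathsf{snr})^{-(1-2/\lambda)},\qquad\lambda>2.\tag{2}$$

The existence of a good test can thus be proved without designing one. It suffices to show that two independent signals overlap substantially under every prior.

We apply (2) to the problem of finding a trail in a maze [2]. An unknown directed path of length $m$ starts at the origin of the planar lattice. Each vertex carries a standard Gaussian variable, whose mean is raised by $\mu$ on the path. Arias-Castro *et al.* [2] proved that

- detection is possible if $\mu\gg(\log m)^{-1/2}$;
- detection is impossible if $\mu\ll(\log m)^{-1}(\log\log m)^{-1/2}$.

Chatterjee and Zeitouni [3] obtained detection at order $(\log m)^{-1/2}$ even when the starting point is unknown. These are the best bounds known to us. We improve both of them and close the gap. With a known or an unknown start, the threshold is

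$$\mu\asymp\frac1{\sqrt{\log m\,\log\log m}}.\tag{3}$$

The idea behind (2) comes from Guo, Shamai and Verdú [1]. They raise the SNR in infinitesimal steps and treat each step as a weak channel whose prior is the current posterior. The divergence from pure noise then grows at half the energy of the conditional mean. We add to this divergence a second-moment functional of the posterior, evaluated at half of the SNR that remains. The sum turns out to be monotone.

The second moment method has been matched by explicit tests in many particular problems, including smoothness classes [4], combinatorial classes [5] and convex cones [6]. Finding the critical SNR from the structure of an arbitrary class is the general aim of [5]. Losses of a factor of two in SNR have been observed, for instance for spiked tensors [7]. We know of no earlier general converse. Inequality (2) may be compared with the fractional expectation-threshold theorem [8], in which a logarithmic loss is unavoidable. The closest relative of our divergence inequality is Samorodnitsky's [9], which bounds the weight enumerator of a binary linear code by its equivocation on an erasure channel. Tracking functionals of the posterior process is the technique of stochastic localization [11]. The identity of [1] was recently used by Zadik [12] to reprove the majorizing measure theorem.

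For the path problem, the prior in [2] is built from the unpredictable paths of Benjamini, Pemantle and Peres [16] and of Häggström and Mossel [17]. Our prior keeps their hierarchical velocity as one component and adds a nonlinear one. Our detectability proof uses chains of points at many scales, as do [3] and Lacoin [18]. We place the chain where the slope of the path is nearly maximal, a device from the affine approximation of Lipschitz functions [19].

Section II proves the divergence inequality in two ways. Section III derives (2), and Section IV proves (3). Technical proofs are in the appendices. Logarithms are natural unless a base is shown, and $C,C_0,C_1$ denote absolute constants.

## II. Divergence and Second Moment

### A. The Gaussian Channel

Let $X$ have a finitely supported law $P$ on $\mathbb R^n$. Let $N$ be independent of $X$, with the standard Gaussian law $\gamma$. Write $P_s$ for the law of $\sqrt s\,X+N$. The relation between mutual information and MMSE has the equivalent form [1, Theorem 5]

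$$\frac{d}{ds}D(P_s\|\gamma)=\frac12\,\mathsf E\big\|\mathsf E[X\mid\sqrt s\,X+N]\big\|^2,\tag{4}$$

where

$$I(X;\sqrt s\,X+N)=\frac s2\,\mathsf E\|X\|^2-D(P_s\|\gamma).\tag{5}$$

The second moment of a prior $Q$ is

$$M(Q,s)=\int\Big(\frac{dQ_s}{d\gamma}\Big)^2d\gamma=\sum_{x,x'}Q(x)Q(x')\,e^{s\langle x,x'\rangle}.$$

Jensen's inequality gives $D(P_s\|\gamma)\le\log M(P,s)$. A bound in the other direction must allow the prior to be reweighted, because rare inputs can dominate the second moment. Define

$$V(P,s)=\min_Q\ \{2D(P\|Q)+\log M(Q,s)\},\tag{6}$$

where $Q$ ranges over distributions on the support of $P$. Up to sign and an additive term, this is the entropic cost of transporting $P$ to itself [13].

**Theorem 1:** For every finitely supported $P$ and every $s\ge0$,

$$D(P_{2s}\|\gamma)\ge V(P,s).\tag{7}$$

*Proof:* See Section II-B.

For example, equiprobable inputs $\pm1$ have $V(P,s)=\log\cosh s$. Then (7) says that their mutual information is at most $\log\big(2/(1+e^{-\mathsf{snr}})\big)$. This bound has the correct slope at zero SNR and the correct limit at infinite SNR.

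### B. The Incremental Channel

Fix the support and regard $V$ as a function of a strictly positive probability vector $p$. Let $\langle\cdot,\cdot\rangle_p$ be the inner product of $L^2(p)$, and let $x^l$ be the $l$th coordinate function.

**Lemma 1:** The function $V$ is smooth in $(p,s)$, and $V(p,0)=0$. The minimizer $Q$ in (6) makes

$$\pi(x,x')=Q(x)Q(x')e^{s\langle x,x'\rangle}/M(Q,s)$$

a coupling of $p$ with itself. The Markov operator $K(x,x')=\pi(x,x')/p(x)$ is self-adjoint on $L^2(p)$, with spectrum in $[0,1]$. There is a function $f$ with $|f|\le\frac32s\max\|x\|^2$ such that, for every $h$ of $p$-mean zero,

$$\partial_sV=\sum_l\langle x^l,Kx^l\rangle_p,\tag{8}$$

$$\frac d{d\epsilon}V\big(p(1+\epsilon h),s\big)\Big|_{0}=-2\langle h,f\rangle_p,\qquad
\frac{d^2}{d\epsilon^2}V\big(p(1+\epsilon h),s\big)\Big|_{0}=2\langle h,K(I+K)^{-1}h\rangle_p.\tag{9}$$

*Proof:* See Appendix A.

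*Proof of Theorem 1:* Let $Y_u=uX+W_u$, where $W$ is a standard Wiener process independent of $X$. Observing this process up to time $u$ is equivalent to observing $X$ at SNR $u$. Let $p_u$ be the posterior and $\hat X_u$ its mean. The filtering equation [20] is

$$dp_u(x)=p_u(x)\,\langle x-\hat X_u,\,dB_u\rangle,$$

where $B$ is the innovations Wiener process. Put $h_l=x^l-\hat X_u^l$, and let $K$ correspond to $(p_u,s-u/2)$. Since $K$ is self-adjoint and fixes constants, (8) becomes

$$\partial_sV=\|\hat X_u\|^2+\sum_l\langle h_l,Kh_l\rangle_{p_u}.$$

Apply Itô's formula to $V(p_u,s-u/2)$ for $0\le u\le2s$. The stochastic integral has a bounded integrand by (9). The drift is

$$-\frac12\|\hat X_u\|^2+\sum_l\Big\langle h_l,\Big(K(I+K)^{-1}-\frac K2\Big)h_l\Big\rangle_{p_u}.$$

The sum is nonnegative, because $z/(1+z)\ge z/2$ on $[0,1]$. By (4), the expectation of the first term cancels the derivative of the divergence. Hence

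$$u\longmapsto D(P_u\|\gamma)+\mathsf E\,V(p_u,s-u/2)$$

is nondecreasing. Its values at $u=0$ and $u=2s$ are the right and left sides of (7). ∎

### C. Mutual Information and Cutoff Rate

**Corollary 1:** If $X$ and $X'$ both have law $P$, with any joint distribution, then

$$I(X;\sqrt{\mathsf{snr}}\,X+N)\le I(X;X')+\frac{\mathsf{snr}}4\,\mathsf E\|X-X'\|^2.\tag{10}$$

*Proof:* For every $Q$, nonnegativity of the divergence from the law of $(X,X')$ to $Q(x)Q(x')e^{s\langle x,x'\rangle}/M(Q,s)$ gives

$$2D(P\|Q)+\log M(Q,s)\ge s\,\mathsf E\langle X,X'\rangle-I(X;X').$$

Combine this with (5) and (7) at $s=\mathsf{snr}/2$. ∎

The chain rule gives (10) only with $\mathsf{snr}/2$ in place of $\mathsf{snr}/4$; compare [10]. Suppose that $P$ is uniform on a constellation with a transitive isometry group. Then the kernel $\exp(-\mathsf{snr}\|x-x'\|^2/4)$, once normalized, is a coupling of $P$ with itself. For this coupling the right side of (10) is the cutoff rate at $2\,\mathsf{snr}$. The cutoff rate of such a constellation is therefore always within 3 dB of its mutual information.

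### D. An Alternative Proof of Theorem 1

A second proof uses the holomorphic representation of Gaussian space [21] and gives an explicit statistic. For any prior $Q$, define the entire function

$$F(z)=\sum_xQ(x)\exp\Big(\sqrt s\sum_l x^lz_l\Big),\qquad z\in\mathbb C^n.$$

Let $N'$ be an independent copy of $N$, and set $\zeta=(N+iN')/\sqrt2$. Direct integration gives $\mathsf E|F(\zeta)|^2=M(Q,s)$. Thus

$$h(y)=\mathsf E\Big|F\Big(\frac{y+iN'}{\sqrt2}\Big)\Big|^2\Big/M(Q,s)$$

is a probability density with respect to $\gamma$.

The law of $\zeta$ is invariant under multiplication by unit complex numbers, and $\log|F|$ is subharmonic on complex lines. Jensen's inequality and the sub-mean-value property give, for every $x\in\mathbb R^n$,

$$\mathsf E\log h(\sqrt{2s}\,x+N)\ge\mathsf E\log\frac{|F(\sqrt s\,x+\zeta)|^2}{M(Q,s)}\ge\log\frac{F(\sqrt s\,x)^2}{M(Q,s)}.\tag{11}$$

For the minimizer in (6), the coupling property in Lemma 1 reads $F(\sqrt s\,x)=M(Q,s)P(x)/Q(x)$. The $P$-average of the right side of (11) is then $V(P,s)$. The $P$-average of the left side is at most $D(P_{2s}\|\gamma)$, which proves (7) again.

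## III. Minimax Detection

### A. Arbitrary Alternatives

Let $\Theta$ be any nonempty subset of $\mathbb R^n$ or of $\ell^2$. In the latter case $N$ is a sequence of independent standard Gaussians. With the infimum over tests $T$ taking values in $[0,1]$, define

$$\mathsf{err}(\mathsf{snr})=\inf_T\Big\{\mathsf E\,T(N)+\sup_{\theta\in\Theta}\mathsf E\big[1-T(\sqrt{\mathsf{snr}}\,\theta+N)\big]\Big\}.$$

**Theorem 2:** For every $\Theta$, every $s>0$ and every $\lambda>2$,

$$\mathsf{err}(s)\ge1-\sqrt{1-1/M(s)},\qquad\mathsf{err}(\lambda s)\le M(s)^{-(1-2/\lambda)}.\tag{12}$$

The first inequality is the classical one. The second needs a passage from an expected logarithm to a tail bound. This is supplied by reverse hypercontractivity, whose usefulness in hypothesis testing was shown in [15].

**Lemma 2:** Let $h>0$ be a density with respect to $\gamma$, with $\log h$ of at most linear growth. Let $\lambda>2$ and $\eta=\lambda/2-1$. There is a density $S>0$ with respect to $\gamma$ such that, for all $\theta$,

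$$\mathsf E\,S(\sqrt{\lambda s}\,\theta+N)^{-\eta}\le\exp\big(-\eta\,\mathsf E\log h(\sqrt{2s}\,\theta+N)\big).\tag{13}$$

*Proof:* Let $\rho^2=1/(1+\eta)=2/\lambda$ and $T_\rho g(y)=\mathsf E\,g(\rho y+\sqrt{1-\rho^2}\,N')$. Borell's inequality [14] states that

$$\mathsf E\,(T_\rho g)(N)^{-\eta}\le\exp(-\eta\,\mathsf E\log g(N))$$

for positive $g$ with integrable logarithm. Take $S=T_\rho h$, and apply the inequality to $g=h(\sqrt{2s}\,\theta+\cdot)$. ∎

*Proof of Theorem 2:* Tests form a weak-* compact subset of $L^\infty(\gamma)$, and each alternative is absolutely continuous with respect to $\gamma$. Hence $\mathsf{err}$ is the supremum of its values on finite subsets of $\Theta$, while $M$ is the infimum of its values on them. We may therefore take $\Theta$ finite and project onto its span. The minimax theorem gives

$$\mathsf{err}(s)=\max_P\int\min(d\gamma,dP_s).\tag{14}$$

For $L=dQ_s/d\gamma$, Hölder's inequality gives $\int\sqrt L\,d\gamma\ge M(Q,s)^{-1/2}$. Total variation is at most $\big(1-(\int\sqrt L\,d\gamma)^2\big)^{1/2}$. This proves the first inequality.

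Let $P^*$ minimize $D(P_{2s}\|\gamma)$ over priors on $\Theta$, and put $h=dP^*_{2s}/d\gamma$. The derivative of the divergence in the direction of any point mass is nonnegative. With Theorem 1, this gives

$$\mathsf E\log h(\sqrt{2s}\,\theta+N)\ge D(P^*_{2s}\|\gamma)\ge\log M(s),\qquad\theta\in\Theta.$$

Take $S$ from Lemma 2 and put $\beta=\eta/(1+\eta)=1-2/\lambda$. For every prior $P$, Hölder's inequality and (13) yield

$$\int\min(d\gamma,dP_{\lambda s})\le\int(S\,d\gamma)^\beta\,(S^{-\eta}dP_{\lambda s})^{1-\beta}\le M(s)^{-\beta}.$$

Now use (14). ∎

### B. The Critical SNR

**Corollary 2:** Suppose that $s_*=\sup\{s:M(s)\le2\}$ is positive and finite. Then

$$\mathsf{err}(\mathsf{snr})\ge1-\sqrt{\mathsf{snr}/s_*}\quad\text{for all }\mathsf{snr},\qquad
\mathsf{err}(\mathsf{snr})\le2^{-\mathsf{snr}/(8s_*)}\quad\text{for }\mathsf{snr}>4s_*.$$

*Proof:* By Lyapunov's inequality, $M(s)^{1/s}$ is nondecreasing. So $M(s)\le2^{s/s_*}$ for $s<s_*$, and $M(s)\ge2^{s/s_*}$ for $s>s_*$. Apply (12) with $\lambda=4$. ∎

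The factor two in Theorem 2 cannot be reduced. For $n$ orthonormal vectors, $M(s)=1+(e^s-1)/n$, which diverges at $s=(1+\epsilon)\log n$. Let $L$ be the likelihood ratio of the uniform prior. For $1<r\le2$, the von Bahr–Esseen inequality gives

$$\int|L-1|^r\,d\gamma\le8\,n^{1-r}e^{r(r-1)\mathsf{snr}/2}.$$

Taking $r$ close to 1 shows that $\mathsf{err}\to1$ whenever $\mathsf{snr}\le(2-\epsilon)\log n$.

### C. A Fixed Prior

When a prior is prescribed, one commonly discards a small set of atypical signals before computing the second moment. This procedure also loses at most 3 dB.

**Corollary 3:** Consider a sequence of finitely supported priors $P$ and of values $s$, in any dimensions. Suppose that $P_{\lambda s}$ is contiguous with respect to $\gamma$ for some fixed $\lambda>2$. Then for every $\epsilon\in(0,1)$ there are priors $Q\le P/(1-\epsilon)$ for which $M(Q,s)$ stays bounded.

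*Proof:* Let $Q$ minimize the second moment under this constraint, and call the minimum $M_0$. Form $F$ and $h$ as in Section II-D. By optimality, $\sum_xQ'(x)F(\sqrt s\,x)\ge M_0$ for every admissible $Q'$. Hence $P\{F(\sqrt s\,X)\ge M_0\}>\epsilon$, since otherwise conditioning $P$ on the complementary event would give a contradiction.

By (11) and (13), the event $\{S>\sqrt{M_0}\}$ has $P_{\lambda s}$-probability at least $\epsilon(1-M_0^{-\eta/2})$. Its $\gamma$-probability is at most $M_0^{-1/2}$. Contiguity forces $M_0$ to be bounded. ∎

## IV. Detection of a Path

### A. The Threshold

A *path* is an integer sequence $x_0,\dots,x_{m-1}$ with steps $\pm1$. We identify it with its set of vertices $(t,x_t)$, and with the indicator vector of that set. The inner product of two paths is then $|x\cap x'|$, and the amplitude is $\mu=\sqrt{\mathsf{snr}}$. The set $\Theta$ consists either of all paths with $x_0=0$, as in [2], or of all paths with $|x_0|\le m$. Write

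$$\Lambda=\log m\,\log\log m.$$

**Theorem 3:** For either choice of $\Theta$ and all sufficiently large $m$,

$$\mathsf{err}(\mathsf{snr})\ge1-C\sqrt{\mathsf{snr}\,\Lambda}\quad\text{for all }\mathsf{snr},\qquad
\mathsf{err}(\mathsf{snr})\le\frac1m\quad\text{for }\mathsf{snr}\ge\frac C\Lambda.$$

This follows from Theorem 2, with $\lambda=4$, and the next two lemmas. Throughout, $m$ is large.

**Lemma 3:** Every prior $Q$ on paths with $|x_0|\le m$ satisfies $M(Q,s)\ge m^2$ for $s\ge C/\Lambda$.

**Lemma 4:** There is a random path $X$ from the origin such that, for every path $x$ from the origin and every $s\le1/(C\Lambda)$,

$$\mathsf E\exp\big(s|X\cap x|\big)\le1+Cs\Lambda.$$

Both proofs involve about $J=\log_2m$ dyadic scales. Across $i$ consecutive scales, the slope of a path can be made uncertain by about $i/J$, but not by more everywhere along the path. The sum $\sum_{i\le J}J/i$ accounts for the value of $\Lambda$.

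### B. Every Prior Has a Large Second Moment

*Proof of Lemma 3:* Let $X\sim Q$ and $J=\lfloor\log_2(m-1)\rfloor$.

We begin with an entropy bound. Let $A$ be a random subset of $X$ with $J+1$ vertices, jointly distributed with $X$ in any way. Put $q(a)=Q\{a\subset X\}$. Given $A=a$, the law of $X$ is supported on $\{a\subset X\}$, so $I(A;X)\ge-\mathsf E\log q(A)$. By Jensen's inequality,

$$\sum_{|a|=J+1}q(a)^2\ge\mathsf E\,\frac{q(A)^2}{P_A(A)}\ge e^{H(A)-2I(A;X)}.$$

Expanding $(1+s)^{|X\cap X'|}$ over subsets therefore gives

$$M(Q,s)\ge s^{J+1}\exp\{2H(A|X)-H(A)\}.\tag{15}$$

Next we locate a steep interval. For $0\le j\le J$, let $r_j$ be the largest slope of a chord of $X$ whose duration is at least $2^j$. Choose $j$ to maximize $r_j+8j/J$, and put $r=r_j$. All slopes lie in $[-1,1]$, so $j\ge3J/4$, and

$$r_{j-i}\le r+8i/J,\qquad0\le i\le j.\tag{16}$$

Let $[b,b+L]$, with $L\ge2^j$, be an interval of slope $r$. Break all ties deterministically. The tuple $U=(j,b,L,X_b,X_{b+L})$ is a function of $X$, and $H(U)\le5\log m$.

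Given $X$, draw $J$ independent gaps $g_1,\dots,g_J$ as follows. Choose a depth $i$ between $\lceil3\log_2J\rceil$ and $\lfloor J/2\rfloor$ with probability $1/(i\sigma)$. The normalizing constant satisfies $\sigma\ge\frac12\log J$. Then choose the gap uniformly among the integers in $[2^{j-i},2^{j-i+1})$. The gaps sum to at most $w=\lceil2L/J^2\rceil$.

Independently, choose $t_0$ uniformly in $\{b,\dots,b+L-w-1\}$. Put $t_k=t_{k-1}+g_k$, and let $A$ consist of the vertices of $X$ at times $t_0,\dots,t_J$.

Write $d_k=X_{t_k}-X_{t_{k-1}}$. Fix $X$ and the gaps, and average $d_k$ over $t_0$. The sum telescopes into $g_k$ increments of $X$, each over a subinterval of $[b,b+L]$ of length $L-w$. Each such increment is at least $rL-w$. Thus

$$\mathsf E[d_k\mid X,g_1,\dots,g_J]\ge g_k\,\frac{rL-w}{L-w}\ge g_k\Big(r-\frac1J\Big).$$

On the other hand, (16) gives $d_k\le(r+8i/J)g_k$, where $i$ is the depth of $g_k$. So $\lfloor(r+8i/J)g_k\rfloor-d_k$ is a nonnegative integer. Its mean given $(U,g_k)$ is at most $18\,i\,2^{j-i}/J$, a number larger than 1.

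A nonnegative integer variable with mean at most $\nu\ge1$ has entropy at most $\log(2e\nu)$. Consequently

$$H(d_k|U,g_k)\le\mathsf E\log\frac{36e\,i\,2^{j-i}}J,\qquad H(g_k|U)=\mathsf E\log\big(\sigma\,i\,2^{j-i}\big).\tag{17}$$

Now $H(A|X)\ge\sum_kH(g_k|U)$. Since $H(t_0,X_{t_0})\le3\log m$, we also have

$$H(A)\le8\log m+\sum_k\big[H(g_k|U)+H(d_k|U,g_k)\big].$$

Substituting these bounds and (17) into (15) yields

$$M(Q,s)\ge s\,m^{-8}\Big(\frac{s\,J\log J}{72e}\Big)^J.$$

This exceeds $m^2$ for $s\ge C/\Lambda$, if $C$ is large enough. ∎

### C. A Prior With a Small Second Moment

From now on $J=\lceil\log_2m\rceil$. A *block of level $j$* is a set of integers $[b2^j,(b+1)2^j)\subset[0,2^J)$. To each block $B$ attach four variables, all independent:

- $\xi_B^1,\xi_B^2,\xi_B^3$, uniform on $[-J^{-1/2},J^{-1/2}]$;
- $\upsilon_B$, uniform on $[-1,1]$.

Define phases and a velocity by

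$$\phi^l_\tau=\sum_{B\ni\tau}\xi^l_B,\qquad
v_\tau=\frac16\sum_{l=1}^3\cos\phi^l_\tau+\frac1{2(J+1)}\sum_{B\ni\tau}\upsilon_B.\tag{18}$$

Then $|v_\tau|\le1$. Put $z_t=\sum_{\tau<t}v_\tau$ and

$$X_t=2\lfloor(z_t+t)/2\rfloor-t.$$

This is a path from the origin, and $0\le z_t-X_t<2$.

Let $A$ be a set of *marked* times. Two consecutive marked times $t<t'$ define a *gap* $G=[t,t')$, of length $g=t'-t$. Let $u$ be the smallest block containing $t$ and $t'$, and let $j$ be its level. Both halves of $u$ contain marked times; call such a block *branching*. Gaps and branching blocks are in one-to-one correspondence.

Let $\Delta$ be the number of levels from $u$ up to the next branching block containing it. If there is none, let $\Delta=J+1-j$. Finally, put

$$\ell=\lceil3\log_2J\rceil,\qquad
\omega(\Delta)=\begin{cases}1,&\Delta<2\ell,\\1/\Delta,&\Delta\ge2\ell.\end{cases}$$

Note that $\sum_{\Delta=1}^J\omega(\Delta)\le C\log J$.

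**Lemma 5:** For every path $x$ and every $A\subset\{0,\dots,m-1\}$,

$$\mathsf P\{X_t=x_t\text{ for all }t\in A\}\le\prod_{\text{gaps of }A}C_1\,J\,\omega(\Delta)\,2^{-j}\Big(\frac{2^j}g\Big)^{3/2}.\tag{19}$$

*Proof:* See Appendix B.

With $\kappa=e^s-1$, we have

$$\mathsf E\,e^{s|X\cap x|}=(1+\kappa)\sum_{A\ni0}\kappa^{|A|-1}\,\mathsf P\{X_t=x_t\text{ for all }t\in A\}.\tag{20}$$

Appendix C sums (19) in (20) and obtains Lemma 4.

## V. Conclusion

Following the posterior along an incremental channel shows that the divergence from Gaussian noise dominates a reweighted second moment at half the SNR. As a result, the second moment method locates the detection threshold of every signal set to within 3 dB. For a directed path in the planar lattice, the critical amplitude is of order $(\log m\log\log m)^{-1/2}$.

We have not determined the leading constant of this threshold, and we have not treated undirected paths. The tests supplied by Theorem 2 are not claimed to be computationally efficient.

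## Appendix A: Proof of Lemma 1

Write $Q\propto pe^f$. Then

$$V(p,s)=\min_f\Big\{\log\sum_{x,x'}p(x)p(x')e^{f(x)+f(x')+s\langle x,x'\rangle}-2\sum_xp(x)f(x)\Big\}.\tag{21}$$

The objective is unchanged when a constant is added to $f$. Modulo constants it is strictly convex, and the diagonal terms make it coercive. Normalize the minimizer so that the double sum equals 1. It is then the unique solution of

$$\sum_{x'}p(x')e^{f(x)+f(x')+s\langle x,x'\rangle}=1\quad\text{for all }x.\tag{22}$$

This is the coupling property. At $s=0$ the solution is $f=0$, so $V(p,0)=0$.

The kernel $e^{s\langle x,x'\rangle}$ is symmetric and positive semidefinite. Hence $K$ is self-adjoint and nonnegative, and being Markov it has spectrum in $[0,1]$. The Jacobian of (22) with respect to $f$ is the invertible matrix $I+K$. So $f$ and $V$ are smooth.

Let $c=s\max\|x\|^2$ and $Z=\sum_xp(x)e^{f(x)}$. Equation (22) gives $|f+\log Z|\le c$. Averaging $e^f$ then gives $|\log Z|\le c/2$, and hence $|f|\le3c/2$.

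Differentiating (21) at its minimizer gives (8). Along $p(1+\epsilon h)$ it gives

$$\frac{dV}{d\epsilon}=-2\sum_xp(x)h(x)f_\epsilon(x),$$

where $f_\epsilon$ is the corresponding solution of (22). The derivative of the logarithm vanishes here because of the coupling property and $\sum_xp(x)h(x)=0$. Differentiating (22) at $\epsilon=0$ gives $(I+K)\dot f=-Kh$. This proves (9). ∎

## Appendix B: Proof of Lemma 5

We first record a density estimate.

**Lemma 6:** Let $\Phi_1,\Phi_2,\Phi_3$ be independent, each a sum of $k\le J$ independent variables uniform on $[-J^{-1/2},J^{-1/2}]$. For any $b_l\ge g/4$ and any real $c_l$, the density of $\sum_lb_l\cos(\Phi_l+c_l)$ is at most $CJ/(gk)$.

*Proof:* Van der Corput's lemma [22, Ch. VIII] gives, for every interval $E$,

$$\Big|\int_Ee^{iy\cos(\phi+c)}\,d\phi\Big|\le C(1+|E|)\,|y|^{-1/2}.$$

The density of $\Phi_l$ is log-concave with variance $k/(3J)$. Its level sets are therefore intervals, and its maximum is at most $C\sqrt{J/k}$. Integrating over the level sets gives

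$$\big|\mathsf E\,e^{iy\cos(\Phi_l+c_l)}\big|\le C\,(k|y|/J)^{-1/2}.$$

The characteristic function of the sum is thus bounded by $\min\{1,C(gk|y|/J)^{-3/2}\}$. Fourier inversion completes the proof. ∎

*Proof of Lemma 5:* Call a gap *active* if $2^j/g\le J^2$ and $\Delta\ge2\ell$. We show that each active gap contributes a factor $CJ/(g\Delta)$, and each other gap a factor $CJ/g$. This implies (19), because $(2^j/g)^{1/2}\omega(\Delta)\ge1$ for an inactive gap.

*1) The variables $\upsilon$.* The event in (19) forces $\sum_{\tau\in G}v_\tau$ to lie within 2 of a prescribed number, for every gap $G$. Each gap contains a block $B_G$ of size greater than $g/4$. The variable $\upsilon_{B_G}$ affects the sum of that gap only. Given all other variables, these constraints are therefore independent, and each has probability at most

$$\min\{1,\,32J/g\}.\tag{23}$$

For an active gap, let $j_*=\max(j-\ell,0)$, and let $G'$ be the union of the level-$j_*$ blocks contained in $G$. Then $|G\setminus G'|\le2g/J$. Condition from now on on every $\upsilon_B$ other than the $\upsilon_{B_G}$. The constraint for $G$ can hold only on the event

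$$\mathcal C_G=\Big\{\Big|\sum_{l=1}^3\sum_{\tau\in G'}\cos\phi^l_\tau-d_G\Big|\le12\Big(1+\frac gJ\Big)\Big\},$$

where $d_G$ is now a fixed number. In view of (23), it remains to prove

$$\mathsf P\Big(\bigcap_{G\text{ active}}\mathcal C_G\Big)\le\prod_{G\text{ active}}\frac C\Delta\Big(1+\frac Jg\Big).\tag{24}$$

*2) Reserved variables.* For an active gap, *reserve* the $k=\lceil\Delta/2\rceil$ blocks that contain $u$ and have levels $j,\dots,j+k-1$. Each contains the same marked times as $u$, and so contains at least two of them. Different gaps reserve different blocks.

Let $\tilde G\ne G$ be an active gap whose branching block $\tilde u$ has level $\tilde j\ge j$. We claim that $\mathcal C_{\tilde G}$ does not depend on the variables reserved for $G$.

- If $\tilde u$ does not contain $u$, the blocks reserved for $G$ are disjoint from $\tilde u$.
- If $\tilde u$ contains $u$, then $j+\Delta\le\tilde j$, so these blocks have level less than $\tilde j-\Delta/2\le\tilde j-\ell$. Each is therefore contained in $\tilde G'$ or disjoint from it. Containment is impossible, since a gap holds only one marked time.

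This proves the claim.

*3) Amplitudes.* For an active gap, write

$$\sum_{\tau\in G'}\cos\phi^l_\tau=\mathrm{Re}\big(e^{i\phi^l_u}Z_l\big),\qquad
\phi_u^l=\sum_{B\supseteq u}\xi^l_B,\qquad Z_l=\sum_{\tau\in G'}e^{i(\phi^l_\tau-\phi^l_u)}.$$

Let $\psi^l_\tau$ be the part of $\phi^l_\tau$ coming from levels below $j_*$. Then $|\phi^l_\tau-\phi^l_u-\psi^l_\tau|\le\ell J^{-1/2}\le1/10$.

The average of $\cos\psi^l_\tau$ over $G'$ has mean at least $5/6$, because $\psi^l_\tau$ has mean zero and variance at most $1/3$. By the bounded-differences variance bound, this average has variance at most

$$\frac1J\sum_{\substack{B\subset G'\\ \text{level}<j_*}}\frac{|B|^2}{|G'|^2}\le\frac1J.$$

Let $\mathcal B_G$ be the event that the average is below $1/2$ for some $l$. Chebyshev's inequality gives $\mathsf P(\mathcal B_G)\le27/J$. The event $\mathcal B_G$ depends only on blocks inside $G$, and none of those is reserved. In particular, these events are independent for different gaps. Outside $\mathcal B_G$ we have $|Z_l|\ge g/4$ for all $l$.

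*4) Integration.* The variables reserved for $G$ enter $\mathcal C_G$ only through their sums in $\phi^l_u$. Given all other variables, Lemma 6 bounds the probability of $\mathcal C_G$ by

$$\mathbf 1_{\mathcal B_G}+\frac C\Delta\Big(1+\frac Jg\Big).$$

This bound involves no reserved variable. By step 2, we may integrate out the reserved variables one gap at a time, in increasing order of $j$. We then average over the independent events $\mathcal B_G$ and use $\Delta\le J$. This proves (24). ∎

## Appendix C: Proof of Lemma 4

For a nonempty subset $A$ of a block $B$, let $W_B(A)$ be $\kappa^{|A|-1}$ times the product in (19). Here $\Delta$ for the highest branching block is computed with the level of $B$ in place of $J$. Define the endpoint weights

$$w_B^-(A)=\Big(\frac{|B|}{\min A-\min B+1}\Big)^{3/4},\qquad
w_B^+(A)=\Big(\frac{|B|}{\max B-\max A+1}\Big)^{3/4}.$$

Both are at least 1. For a block $B$ of level $j$, put

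$$\alpha_j=2^{-j}\sum_{\emptyset\ne A\subset B}W_B(A)\,w_B^-(A)\,w_B^+(A),\qquad
\beta_j=\sum_{\min B\in A\subset B}W_B(A)\,w_B^+(A).$$

By (20) and Lemma 5, it suffices to bound $(1+\kappa)\beta_J$. Let

$$C_0=\sup_n\frac1n\sum_{b=1}^n\Big(\frac nb\Big)^{3/4}\Big(\frac n{n+1-b}\Big)^{3/4}<\infty,\qquad
\epsilon=C_1\kappa J\sum_{\Delta=1}^J\omega(\Delta).$$

Singletons contribute at most $C_0$ to $\alpha_j$, and exactly 1 to $\beta_j$.

Suppose $|A|\ge2$. Let its highest branching block have level $i$, and be the $b$th of the $n=2^{j-i}$ such blocks in $B$. Let its halves be $u_0,u_1$, containing the parts $A_0,A_1$ of $A$. If $g$ is the length of the gap between these parts, then

$$W_B(A)=C_1\kappa J\,\omega(j+1-i)\,2^{-i}\,(2^i/g)^{3/2}\,W_{u_0}(A_0)\,W_{u_1}(A_1).$$

The length $g$ is at least each of $\max u_0-\max A_0+1$ and $\min A_1-\min u_1+1$. Therefore

$$(2^i/g)^{3/2}\le2^{3/2}\,w^+_{u_0}(A_0)\,w^-_{u_1}(A_1).$$

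Moreover,

$$w^-_B(A)\le\Big(\frac{2n}b\Big)^{3/4}w^-_{u_0}(A_0),\qquad
w^+_B(A)\le\Big(\frac{2n}{n+1-b}\Big)^{3/4}w^+_{u_1}(A_1).$$

Sum over $A_0$, $A_1$, $b$ and $i$, noting that only $b=1$ occurs in $\beta_j$. The result is

$$\alpha_j\le C_0+2C_0\,\epsilon\max_{i<j}\alpha_i^2,\qquad
\beta_j\le1+3\,\epsilon\max_{i<j}\alpha_i\beta_i.$$

We have $\alpha_0=\beta_0=1$. If $12C_0^2\epsilon\le1$, induction gives $\alpha_j\le2C_0$ and $\beta_j\le1+12C_0\epsilon$ for all $j\le J$. Finally, $\epsilon\le Cs\Lambda$ for $s\le1$, and the lemma follows. ∎

## References

[1] D. Guo, S. Shamai (Shitz), and S. Verdú, "Mutual information and minimum mean-square error in Gaussian channels," *IEEE Trans. Inf. Theory*, vol. 51, 2005.

[2] E. Arias-Castro, E. J. Candès, H. Helgason, and O. Zeitouni, "Searching for a trail of evidence in a maze," *Ann. Statist.*, vol. 36, 2008.

[3] S. Chatterjee and O. Zeitouni, "Thresholds for detecting an anomalous path from noisy environments," *Ann. Appl. Probab.*, vol. 28, 2018.

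[4] Yu. I. Ingster and I. A. Suslina, *Nonparametric Goodness-of-Fit Testing Under Gaussian Models*. Springer, 2003.

[5] L. Addario-Berry, N. Broutin, L. Devroye, and G. Lugosi, "On combinatorial testing problems," *Ann. Statist.*, vol. 38, 2010.

[6] Y. Wei, M. J. Wainwright, and A. Guntuboyina, "The geometry of hypothesis testing over convex cones: Generalized likelihood ratio tests and minimax radii," *Ann. Statist.*, vol. 47, 2019.

[7] A. Perry, A. S. Wein, and A. S. Bandeira, "Statistical limits of spiked tensor models," *Ann. Inst. H. Poincaré Probab. Statist.*, vol. 56, 2020.

[8] K. Frankston, J. Kahn, B. Narayanan, and J. Park, "Thresholds versus fractional expectation-thresholds," *Ann. of Math.*, vol. 194, 2021.

[9] A. Samorodnitsky, "An upper bound on $\ell_q$ norms of noisy functions," *IEEE Trans. Inf. Theory*, vol. 66, 2020.

[10] A. Kolchinsky and B. D. Tracey, "Estimating mixture entropy with pairwise distances," *Entropy*, vol. 19, 2017.

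[11] R. Eldan, "Thin shell implies spectral gap up to polylog via a stochastic localization scheme," *Geom. Funct. Anal.*, vol. 23, 2013.

[12] I. Zadik, "A Bayesian proof and interpretation of Talagrand's majorizing measure theorem," arXiv:2605.30321, 2026.

[13] J. Feydy, T. Séjourné, F.-X. Vialard, S. Amari, A. Trouvé, and G. Peyré, "Interpolating between optimal transport and MMD using Sinkhorn divergences," in *Proc. AISTATS*, 2019.

[14] C. Borell, "Positivity improving operators and hypercontractivity," *Math. Z.*, vol. 180, 1982.

[15] J. Liu, R. van Handel, and S. Verdú, "Second-order converses via reverse hypercontractivity," *Math. Stat. Learn.*, vol. 2, 2019.

[16] I. Benjamini, R. Pemantle, and Y. Peres, "Unpredictable paths and percolation," *Ann. Probab.*, vol. 26, 1998.

[17] O. Häggström and E. Mossel, "Nearest-neighbor walks with low predictability profile and percolation in $2+\epsilon$ dimensions," *Ann. Probab.*, vol. 26, 1998.

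[18] H. Lacoin, "New bounds for the free energy of directed polymers in dimension 1+1 and 1+2," *Comm. Math. Phys.*, vol. 294, 2010.

[19] S. Bates, W. B. Johnson, J. Lindenstrauss, D. Preiss, and G. Schechtman, "Affine approximation of Lipschitz functions and nonlinear quotients," *Geom. Funct. Anal.*, vol. 9, 1999.

[20] R. S. Liptser and A. N. Shiryaev, *Statistics of Random Processes I*, 2nd ed. Springer, 2001.

[21] V. Bargmann, "On a Hilbert space of analytic functions and an associated integral transform," *Comm. Pure Appl. Math.*, vol. 14, 1961.

[22] E. M. Stein, *Harmonic Analysis*. Princeton Univ. Press, 1993.
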